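\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Gm{\mathbb{G}_{\rm m}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\bT{\mathbf{T}}
\def\kb{\overline{k}}
\def\dd{\mathrm{d}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Counting points of fixed degree in general position over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

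\begin{document}

\begin{abstract}
Let $k$ be a number field of degree $d$, and let $n\geq 3$ and $e\geq 2$. We show that, outside a proper closed subset of $\Sym^e\P^n$, the number of points of $\P^n$ of degree $e$ over $k$ and height at most $X$ is $SX^{de(n+1)}$ up to a power-saving error. Here $S$ is the sum of the Schanuel constants of all extensions of $k$ of degree $e$, and we prove that it converges. This establishes the asymptotic of Batyrev and Manin for all these symmetric powers; earlier formulas of this shape required $n>e$. We prove the analogous formula for integral points, and for points with prescribed Galois group. For primitive groups other than $A_e$ and $S_e$, no exceptional set is needed once $n\geq 15$. As an application we count decomposable forms. The proofs use the recent uniform Bombieri--Lang theorem of Alp\"oge et al.
\end{abstract}

\maketitle

\section{Introduction}
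This paper determines, in every degree, how many algebraic points of bounded height lie in general position in a projective or affine space of dimension at least three.

Fix a number field $k$ of degree $d$, and let $H$ be the absolute multiplicative Weil height. Let $N_k(n,e,X)$ be the number of $P\in\P^n(\kb)$ with $[k(P):k]=e$ and $H(P)\leq X$. For a number field $K$, with the usual notation for its invariants, put
$$
q_K=r_K+s_K-1,\qquad \beta_K=\frac{2^{r_K}(2\pi)^{s_K}}{\sqrt{|\Delta_K|}},\qquad S_K(n)=\frac{h_KR_K}{w_K\zeta_K(n+1)}\,\beta_K^{n+1}(n+1)^{q_K}.
$$
Schanuel's theorem \cite{Sch79} says that $N_k(n,1,X)\sim S_k(n)X^{d(n+1)}$. Adding it up over the set $\cC_e$ of fields $K\subset\kb$ of degree $e$ over $k$ suggests the formula
\begin{equation}\label{eq:naive}
N_k(n,e,X)\sim S_k(n,e)X^{de(n+1)},\qquad S_k(n,e)=\sum_{K\in\cC_e}S_K(n).
\end{equation}
For $k=\Q$ this is due to Schmidt \cite{Sch95a} when $n>e=2$ and to Gao \cite{Gao95} when $n>e>2$. Widmer \cite{Wid09} proved it for any $k$ when $n>5e/2+4+2/(de)$, and Guignard \cite{Gui17} obtained further results by a zeta function method. The study of the function field analogue was begun by Thunder and Widmer \cite{TW13}.

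The picture for integral points is similar. Algebraic integers of fixed degree were counted by Chern and Vaaler \cite{CV01} and by Barroero \cite{Bar14}. Widmer \cite{Wid16} proved the integral version of \eqref{eq:naive} for $n\geq e+8$. Behajaina and Shankar \cite{BS26}, whose paper was our starting point, proved it over function fields for $n>e$, apart from three pairs $(n,e)$.

In all these sums over fields the dimension exceeds the degree, for two reasons. First, \eqref{eq:naive} is false for $n<e$, because by Masser and Vaaler \cite{MV07} a single line carries $\gg X^{de(e+1)}$ points. Second, the convergence of $S_k(n,e)$ for small $n$ is tied to Linnik's conjecture on the number of fields. For $n=3$ it implies that $O(D^{3/2+\varepsilon})$ fields $K\in\cC_e$ have $|\Delta_K|\leq D$, whereas the bound of Lemke Oliver and Thorne \cite{LT22} over $\Q$ is $D^{O((\log e)^2)}$.

Geometry predicts that \eqref{eq:naive} should nevertheless hold for points in general position. A point $P$ of degree $e$ defines a $k$-rational point $[P]$ of $\Sym^e\P^n$, and the remaining $k$-rational points form a thin set. For $n\geq3$ this variety is a terminal Fano variety of Picard number one, and $H(P)^{de(n+1)}$ is an anticanonical height of $[P]$. The conjecture of Batyrev and Manin \cite{BM90,BT98} therefore predicts an asymptotic $cX^{de(n+1)}$ once accumulating subvarieties are removed. This point of view is developed in \cite{LR14}, \cite[\S4.5]{ESZ23} and \cite{BDLPR25}. We know of no published case with $3\leq n<e$.

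We prove the prediction for all $e$. For a closed subset $Z\subset\Sym^e\P^n$, let $N_k(n,e,X;Z)$ count those points of $N_k(n,e,X)$ for which $[P]\notin Z$. Let $N_{\cO_k}(n,e,X;Z)$ count those among them that have the form $(1:\alpha_1:\dots:\alpha_n)$ with algebraic integers $\alpha_j$.

\begin{thm}\label{thm:main1}
Let $n\geq3$ and $e\geq2$. The series $S_k(n,e)$ converges. There are $\delta>0$ and a proper closed subset $Z_0\subset\Sym^e\P^n$, of dimension less than $e(n+4)/2$, such that for every proper closed $Z\supset Z_0$,
$$
N_k(n,e,X;Z)=S_k(n,e)X^{de(n+1)}+O\big(X^{de(n+1)-\delta}\big).
$$
\end{thm}

For integral points the main term involves the polynomials
$$
L_K(x)=\sum_{i=0}^{q_K}\binom{q_K}{i}\frac{x^i}{i!}.
$$

\begin{thm}\label{thm:main2}
Let $n\geq3$ and $e\geq2$. The series $\sum_{K\in\cC_e}\beta_K^n$ converges. There are $\delta$ and $Z_0$ as in Theorem \ref{thm:main1} such that for every proper closed $Z\supset Z_0$,
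$$
N_{\cO_k}(n,e,X;Z)=X^{den}\sum_{K\in\cC_e}\beta_K^nL_K(\log X^{den})+O\big(X^{den-\delta}\big).
$$
\end{thm}

The hypothesis $n\geq3$ cannot be dropped, since both series diverge for $n=e=2$ \cite{Sch95a,Wid16}. For $n=2$ an additional logarithm is expected, and we do not prove an asymptotic formula in that case. Note that $\Sym^e\P^n$ has dimension $en$, so for large $n$ the exceptional set has at most about half the dimension.

Both theorems hold one Galois group at a time, and then often in smaller dimension. For $g\in S_e$, let $\ind(g)$ be $e$ minus the number of cycles of $g$. For a transitive group $G\leq S_e$, let $\ind(G)=\min_{g\neq1}\ind(g)$, and let $\cC_G\subset\cC_e$ consist of the fields whose Galois group over $k$ is conjugate to $G$. We define $N_k(n,G,X;Z)$ and $N_{\cO_k}(n,G,X;Z)$ by adding the condition $k(P)\in\cC_G$.

\begin{thm}\label{thm:groups}
Let $e\geq2$, let $G\leq S_e$ be transitive, and assume that $n\ind(G)\geq3$. There are $\delta>0$ and a proper closed subset $Z_0\subset\Sym^e\P^n$, of dimension less than $e(n+4)/2$, such that for every proper closed $Z\supset Z_0$,
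\begin{align*}
N_k(n,G,X;Z)&=X^{de(n+1)}\sum_{K\in\cC_G}S_K(n)+O\big(X^{de(n+1)-\delta}\big),\\
N_{\cO_k}(n,G,X;Z)&=X^{den}\sum_{K\in\cC_G}\beta_K^nL_K(\log X^{den})+O\big(X^{den-\delta}\big)\qquad\text{if }n\geq2,
\end{align*}
and the series converge. If $G$ is primitive, $G\neq A_e,S_e$ and $n\geq15$, one can take $Z_0=\emptyset$.
\end{thm}

The heart of the paper is the following estimate, which says that almost all points in general position generate fields of very small discriminant.

\begin{thm}\label{thm:tail}
Let $G$ and $n$ be as in Theorem \ref{thm:groups}, and let $\eta>0$. There are $\delta>0$ and a proper closed $Z\subset\Sym^e\P^n$ such that the points with $|\Delta_{k(P)}|>X^\eta$ contribute $O(X^{de(n+1)-\delta})$ to $N_k(n,G,X;Z)$ and, if $n\geq2$, contribute $O(X^{den-\delta})$ to $N_{\cO_k}(n,G,X;Z)$.
\end{thm}

The variety $\Sym^e\P^n$ also parametrizes, up to scalars, the forms of degree $e$ in $n+1$ variables that are \emph{decomposable}, that is, products of linear forms over $\kb$. Write $H(F)$ for the height of the coefficient vector of a form $F$.

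\begin{cor}\label{cor:forms}
Let $n$, $e$ and $Z$ be as in Theorem \ref{thm:main1}. The number of proportionality classes of irreducible decomposable forms $F\in k[u_0,\dots,u_n]$ of degree $e$ with $H(F)\leq X$ and $F\notin Z$ is asymptotic to $cX^{d(n+1)}$, where $c>0$ depends only on $k$, $n$ and $e$.
\end{cor}

All these results depend on the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Alp26}, stated below as Theorem \ref{thm:UBL}. At present its proof is available as a Lean formalization \cite[Remark 2.17]{BP26}. We use it as a black box, and we make no claim that $Z_0$ or the implied constants are effective.

Ben-Porath \cite{BP26} recently used that theorem to bound the number of polynomials with a given Galois group. We take three devices from his paper: slicing into varieties of general type, auxiliary variables that remove the loss from rounding (both in Lemma \ref{lem:count}), and weights on pairs of conjugates (Lemma \ref{lem:sub}(2)). The summation over fields goes back to Schmidt \cite{Sch95a}.

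The new step is a sieve, in the spirit of Ekedahl \cite{Eke91}, that turns such upper bounds into an asymptotic formula. We adjoin the product $m$ of the ramified primes as a variable, together with the quotients $f_j/m$, where the $f_j$ are polynomials vanishing when conjugates collide. Because $(\P^n)^e/G$ is terminal, this lowers the counting exponent. Terminality comes from the Reid--Tai computation \cite{Rei87}, whose relevance to counting fields was observed by Yasuda \cite{Yas14}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools. Theorem \ref{thm:tail} is proved in Section \ref{sec:tail}. In Section \ref{sec:main} we sum over the fields, shrink the exceptional set, and obtain Theorems \ref{thm:main1}--\ref{thm:groups}. Section \ref{sec:forms} treats decomposable forms.

\section{Preliminaries on Varieties and Number Fields}\label{sec:prelim}
Implied constants may depend on $k$, $n$, $e$ and on any varieties and parameters that have been fixed. They never depend on $X$, on a box $\bT$, or on a field $K\in\cC_e$. We treat two cases in parallel. In the \emph{projective case} we put $a=n+1$. In the \emph{integral case} we put $a=n$, assume $n\geq2$, and consider only points $(1:\alpha_1:\dots:\alpha_n)$ with integral $\alpha_j$.

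\subsection{Fibres of general type}

\begin{thm}[{\cite{Alp26}, as stated in \cite[Theorem 2.16]{BP26}}]\label{thm:UBL}
For every $D\geq1$ there is $C_D$ with the following property. Let $N\leq D$, and let $V\subset\A^N_{\overline\Q}$ be defined by polynomials of degree at most $D$. Then $V\cap\Q^N$ is covered by at most $C_D$ irreducible closed subsets of $V$. Each is defined by polynomials of degree at most $C_D$, and each is either a point or a positive-dimensional variety not of general type.
\end{thm}

For $k=\Q$, the next lemma is essentially \cite[Proposition 3.6]{BP26}.

\begin{lem}\label{lem:fibres}
Let $W$ be a geometrically integral affine $k$-variety, and let $\psi:W\to\A^r$ be a dominant $k$-morphism whose geometric generic fibre is integral and of general type. There is a proper closed $E\subset W$ such that the fibres of $\psi$ on $(W\setminus E)(k)$ have bounded cardinality.
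\end{lem}

\begin{proof}
Call an irreducible variety \emph{bad} if it has positive dimension and is not of general type. We use two standard facts. If an irreducible family of subvarieties covers a dense subset of a variety of general type, its geometric generic member is not bad. If a variety dominates a variety of general type and the components of the geometric generic fibre are not bad, then it is of general type \cite{Vie83}. By induction on the number of factors, these imply that a bad subvariety of a product has bad image closure in one of the factors.

For $z\in k^r$, apply Theorem \ref{thm:UBL} to the Weil restriction to $\Q$ of the fibre $W_z$. Over $\overline\Q$ it is the product of the conjugates $W_z^\sigma$, and $y\in W_z(k)$ corresponds to $(\sigma y)_\sigma$. Project each bad subvariety to a suitable factor and conjugate back. This shows that, with boundedly many exceptions, the points of $W_z(k)$ lie on bad subvarieties of $(W_z)_{\kb}$ of bounded degree.

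The irreducible subvarieties of bounded degree of the fibres of $\psi$ form finitely many irreducible families. After stratifying, we may assume that each family has a simultaneous smooth projective model. If a family dominates $W$, its generic member is not bad by the first fact. By upper semicontinuity of plurigenera, no member is then bad. So we can take for $E$ the closure of the union of the other families and their Galois conjugates.
\end{proof}

\subsection{Volume forms and valuations}
Let $L$ be the function field of a variety of dimension $r$ over $\kb$. A \emph{valuation} of $L$ will mean $v=\rho\ord_E$, where $\rho\in\Q_{>0}$ and $E$ is a prime divisor on a normal model. It is \emph{normalized} if $\rho=1$. The value of $v$ on a tuple, or on a polynomial, is its least value on the entries, or on the coefficients.

A \emph{volume form} is an expression $\omega=f^\theta\omega_0$, where $f\in L^*$, $\theta\in\Q$ and $\omega_0$ is a nonzero rational $r$-form. Two expressions are identified if they have a common tensor power. Thus a volume form on a finite Galois extension of $L$ comes from $L$ as soon as one of its powers is invariant. The \emph{log discrepancy} is
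$$
A(\omega,v)=\rho\,(1+\ord_E\omega),
$$
and we put $A(\omega,v)=0$ for the trivial valuation. We need the following properties; compare \cite[\S2.3]{KM98}.
\begin{itemize}
\item[(A1)] $A(f^\theta\omega,v)=\theta v(f)+A(\omega,v)$. On a geometric mean of volume forms, $A$ is the mean of the values. On a nonzero sum of $r$-forms, it is at least their minimum.
\item[(A2)] $A(\omega,v)$ is unchanged when $\omega$ and $v$ are extended to a finite extension of $L$.
\item[(A3)] If $\omega=\dd f_1\wedge\dots\wedge\dd f_r\neq0$, then $A(\omega,v)\geq\sum v(f_i)$. If all $v(f_i)\geq0$, then also $A(\omega,v)\geq\rho$.
\item[(A4)] Let $v$ be a normalized valuation of a purely transcendental extension $L(u_1,\dots,u_h)$, and let $\Omega=\omega\wedge\dd u_1\wedge\dots\wedge\dd u_h$. Then $v|_L$ is trivial or an integer multiple of a normalized valuation, and
$$A(\Omega,v)\geq A(\omega,v|_L)+\sum_i v(u_i).$$
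If $v|_L$ is trivial and all $v(u_i)\geq0$, then $A(\Omega,v)\geq1$.
\end{itemize}
Here (A2) is the Hurwitz formula, and (A3) holds because a wedge of logarithmic differentials has at most simple poles. The first part of (A4) follows from Abhyankar's inequality and \cite[Lemma 2.45]{KM98}. For the rest, write $\omega=f^\theta\dd f_1\wedge\dots\wedge\dd f_r$ and apply (A3). When $v|_L$ is nontrivial, one takes for $f_1$ a uniformizer and for $f_2,\dots,f_r$ lifts of a transcendence basis of the residue field.

\subsection{Points in boxes}
A \emph{box} is a family $\bT=(T_\sigma)$ of real numbers $T_\sigma=T_{\overline\sigma}\geq1$, indexed by the embeddings $\sigma:k\to\C$. We put $|\bT|=\prod T_\sigma$. By Dirichlet's unit theorem, any conjugation-invariant family of positive numbers with product $1$ agrees, up to bounded factors, with $(|\sigma u|)_\sigma$ for a unit $u$. In particular,
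\begin{equation}\label{eq:box}
\#\{x\in\cO_k\mid |\sigma x|\leq T_\sigma\text{ for all }\sigma\}\asymp|\bT|.
\end{equation}

\begin{defn}\label{def:exp}
Let $Y$ be a geometrically integral affine $k$-variety. Let $\phi=(\phi_j)$ be finitely many regular functions, with weights $w_j\in\Q_{>0}$, which define a map that is generically finite onto its image. Put $\lambda(v)=\max\{0,\max_j(-v(\phi_j)/w_j)\}$. For $\alpha\geq0$, we say that $Y$ has \emph{exponent at most $\alpha$} if there is a volume form $\omega$ on $\kb(Y)$ such that every normalized valuation $v$ satisfies
$$
A(\omega,v)\geq-\alpha\lambda(v),\qquad\text{and}\qquad A(\omega,v)\geq1\ \text{ if }\lambda(v)=0.
$$
\end{defn}

These inequalities then also hold for positive integer multiples of $v$.

\begin{lem}\label{lem:count}
Suppose that $Y$ has exponent at most $\alpha$, and let $\varepsilon>0$. There is a proper closed $Y_0\subset Y$ such that, for every integer $N\geq1$ and every box $\bT$,
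$$
\#\{y\in(Y\setminus Y_0)(k)\mid N\phi_j(y)\in\cO_k,\ |\sigma\phi_j(y)|\leq NT_\sigma^{w_j}\text{ for all }j,\sigma\}\ll_N|\bT|^{\alpha+\varepsilon}.
$$
\end{lem}

\begin{proof}
Choose a positive integer $M$ with all $M/w_j\in\Z$. Replacing $\phi_j$, $T_\sigma$, $\alpha$, $\varepsilon$ by $\phi_j^{M/w_j}$, $T_\sigma^M$, $\alpha/M$, $\varepsilon/M$, we may assume that all weights are $1$. Fix integers $r>\alpha+2$ and $p>\max\{r,2/\varepsilon\}$. Let $h$ be the largest integer with
$$\alpha':=\alpha+(h+1)/p<r.$$
Then $h\geq p>r$ and $r-h/p\leq\alpha+\varepsilon$. Put
$$
W=Y\times\A^h,\qquad\Phi=(\phi,u_1^p,\dots,u_h^p),\qquad\Omega=\omega\wedge\dd u_1\wedge\dots\wedge\dd u_h.
$$
For a normalized valuation $v$ of $\kb(W)$, let $\Lambda=\max\{0,-v(\Phi)\}\in\Z$. We claim that
\begin{equation}\label{eq:poles}
A(\Omega,v)-1\geq-\alpha'\Lambda.
\end{equation}
We use (A4). If $\Lambda=0$, then $A(\Omega,v)\geq1$. If $\Lambda\geq1$ and all $v(u_i)\geq0$, the left side is at least $-(\alpha+1)\Lambda$. If some $v(u_i)<0$, then $\Lambda\geq p$, and the left side is at least $-\alpha\Lambda-h\Lambda/p-\Lambda/p$. This proves \eqref{eq:poles}.

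Take a smooth projective model $\overline W$ on which $(1:\Phi)$ is a morphism, and let $D$ be the pullback of the hyperplane at infinity. The divisor $D$ is big, and \eqref{eq:poles} says that $\mathrm{div}(\Omega)+\alpha'D\geq0$. Hence $K_{\overline W}+rD$ is big. Since $r<\dim W$, Bertini's theorems and adjunction show that the preimage of a general linear space of codimension $r$ is smooth, irreducible and of general type. So there are $r$ linear forms in $\Phi$ with integer coefficients which define a map $\psi:W\to\A^r$ as in Lemma \ref{lem:fibres}. Choose a nonzero $\Psi\in k[Y][u_1,\dots,u_h]$ vanishing on the resulting set $E$, and let $Y_0$ be the common zero set of its coefficients.

We may assume that $|\bT|$ is large. By \eqref{eq:box}, the set $U$ of $u\in\cO_k$ with all $|\sigma u|\leq T_\sigma^{1/p}$ has $\gg|\bT|^{1/p}$ elements. For each $y$ that we count, $\Psi(y,\cdot)$ is a nonzero polynomial of bounded degree, so it is nonzero on at least half of $U^h$. On all the resulting points $(y,u)$ together, $\psi$ takes $O_N(|\bT|^r)$ values by \eqref{eq:box}, each boundedly often. The number of $y$ is therefore $O_N(|\bT|^{r-h/p})$.
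\end{proof}

\subsection{Points over a fixed field}
Let $e\geq2$ and $K\in\cC_e$. In the projective case put $c_K=S_K(n)$ and $M_K(X)=c_KX^{dea}$. In the integral case put $c_K=\beta_K^n$ and $M_K(X)=c_KX^{dea}L_K(\log X^{den})$.

\begin{lem}\label{lem:fixed}
Let $Z\subset\Sym^e\P^n$ be a proper closed subset. For $X\geq1$, the number of points $P$ with $k(P)=K$, $H(P)\leq X$ and $[P]\notin Z$ is
$$M_K(X)+O\big(|\Delta_K|^{n+1}X^{dea-1/2}\big).$$
\end{lem}

\begin{proof}
In the projective case, \cite[Theorem 3.1]{Wid10} shows that there are $M_K(X)+O(h_KR_KX^{dea-1})$ points with $k(P)=K$ and $H(P)\leq X$, and we have $h_KR_K\ll|\Delta_K|$. In the integral case, \cite[Corollary 2.1]{Wid16} gives $M_K(X)+O(X^{dea-1}(\log2X)^{q_K})$ for the points whose ratios $\alpha_i/\alpha_j$ generate $K$. Every other point with $k(P)=K$ has two proportional conjugate vectors, which is a proper closed condition because $n\geq2$. So it suffices to bound the number of points with $[P]$ in a proper closed set. The coordinates of the conjugates of such points satisfy a fixed nonzero polynomial equation $\Psi=0$, multihomogeneous in the projective case.

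Let $(R_\tau)$ be a box for the field $K$, and write $\prod R_\tau=R^{de}$. For the norm $\|x\|=\max_\tau|\tau x|/R_\tau$, every nonzero $x\in\cO_K$ has $\|x\|\geq1/R$, since $|\Nm x|\geq1$. In a reduced basis of $\cO_K$, the elements with $\|x\|\leq1$ therefore have coordinates $O(R)$. In these coordinates $\Psi$ becomes a nonzero polynomial of bounded degree in $dea$ integer variables. Hence it has $O(R^{dea-1})$ zeros in $\cO_K^a$ with all entries in the box.

In the integral case, $O((\log2X)^{de})$ dyadic boxes with $R\ll X$ cover all the points. In the projective case, let the coordinates $x$ of $P$ generate the fractional ideal $\mathfrak a$. Minkowski's theorem gives a nonzero $\xi\in\mathfrak a^{-1}$ with $|\tau(\xi x_j)|\leq|\Delta_K|^{1/(2de)}H(P)$ for all $\tau$ and $j$. So one box with $R=|\Delta_K|^{1/(2de)}X$ suffices.
\end{proof}

\section{Proof of Theorem \ref{thm:tail}}\label{sec:tail}
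Put $B=X^{de}$. We call $P$ a \emph{$G$-point} if $k(P)\in\cC_G$. For each $G$-point we order the conjugates so that $\Gal(\kb/k)$ permutes them through $G$. This gives a $k$-rational point $\langle P\rangle$ of $(\P^n)^e/G$, and the map $P\mapsto\langle P\rangle$ is at most $e$-to-one.

\subsection{The norm form}
Write the points of $(\A^n)^e\subset(\P^n)^e$ as $(x_1,\dots,x_e)$, where $x_i=(x_{i0},\dots,x_{in})$ and $x_{i0}=1$. Let $V$ be a geometrically integral closed subvariety of $(\A^n)^e/G$ on which the $x_i$ are generically distinct. In this section $V$ will be the whole space, but we need the general case in Section \ref{sec:main}.

In the projective case put $Y_V=V\times\Gm$, with coordinate $t$ on $\Gm$. In the integral case put $Y_V=V$ and $t=1$. The coefficients of
$$
F=t\prod_{i=1}^e(x_{i0}u_0+\dots+x_{in}u_n)
$$
are regular functions on $Y_V$ that define a map with finite fibres. We give them weight $1$.

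\begin{lem}\label{lem:lift}
There are $O((\log2X)^d)$ boxes $\bT$ with $|\bT|\asymp B$ that have the following property. If $P$ is a $G$-point with $H(P)\leq X$ and $\langle P\rangle\in V$, then $\langle P\rangle$ lifts to a point of $Y_V(k)$ at which all the coefficients of $F$ lie in $\cO_k$ and in a common one of these boxes.
\end{lem}

\begin{proof}
We have $H(F)\asymp H(P)^e$ by \cite[\S1.6]{BG06}, so $H(F)^d\ll B$. In the integral case the coefficients are integral and one of them is $1$, so dyadic boxes suffice. In the projective case, choose $t\in k^*$ so that the coefficients generate one of a fixed finite set of integral ideals. After multiplying $t$ by a unit, all their conjugates are $O(B^{1/d})$.
\end{proof}

\subsection{Valuations of the quotient}\label{ss:val}
Let $\widetilde V\subset(\A^n)^e_{\kb}$ be an irreducible component of the preimage of $V$. The extension $\kb(\widetilde V)(t)/\kb(Y_V)$ is Galois, and its group is the stabilizer of $\widetilde V$ in $G$. Let $v$ be a normalized valuation of $\kb(Y_V)$, and extend it to $\kb(\widetilde V)(t)$. Its inertia group is cyclic, generated by some $g\in G$ of order $\mu$, and its value group is $\mu^{-1}\Z$. There is a primitive $\mu$-th root of unity $\zeta$ such that
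\begin{equation}\label{eq:inertia}
g(z)/z\ \text{ has residue }\ \zeta^{\mu v(z)}\qquad\text{for all }z\neq0.
\end{equation}
Let $j(i)$ be the least index $j$ that minimizes $v(x_{ij})$, and put
$$
y_{ij}=\frac{x_{ij}}{x_{i,j(i)}},\qquad s=\frac{t}{\prod_iy_{i0}},\qquad\delta_{ii'}=\min_{j,l}v(y_{ij}y_{i'l}-y_{il}y_{i'j})\geq0.
$$
Then $F=s\prod_i(y_{i0}u_0+\dots+y_{in}u_n)$.

\begin{lem}\label{lem:val}
The following statements hold.
\begin{enumerate}
\item $v(F)=v(s)\in\Z$. In the integral case $v(F)\leq0$, with equality only if all $j(i)=0$.
\item If $\delta_{ii'}>0$, then $j(i)=j(i')$ and $\delta_{ii'}=v(y_i-y_{i'})$.
\item If $i\neq i'$ lie in a common cycle of $g$ of length $\ell$, then $\delta_{ii'}\geq1/\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Gauss's lemma and the definition of $s$. In (2), the residues of $y_i$ and $y_{i'}$ are proportional. Both have first nonzero entry $1$, so they are equal, and the formula follows on taking $l=j(i)$. For (3), note that $g$ preserves $v$, so it permutes the $y_i$, and it acts trivially on residues. Hence $\delta_{ii'}>0$. The entries of $y_i-y_{i'}$ are fixed by $g^\ell$, so $\delta_{ii'}\in\ell^{-1}\Z$ by \eqref{eq:inertia}.
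\end{proof}

\subsection{Detecting ramification}
For the rest of this section, $V=(\A^n)^e/G$ and $Y=Y_V$. Consider the products of $e$ linear forms in which the factors fall into at most $e-\ind(G)$ proportionality classes. Together with $0$, they form a closed cone $\Sigma$ defined over $\Q$. Fix $b\geq3e^2$ so large that $\Sigma$ is cut out by homogeneous polynomials of degree $b$. Let $f=(f_j)$ be a basis, with integer coefficients, of the homogeneous polynomials of degree $b$ that vanish on $\Sigma$. We regard $f_j=f_j(F)$ as a function on $Y$.

\begin{lem}\label{lem:ram}
Let $y\in Y(k)$ be a lift of $\langle P\rangle$ at which $F$ has integral coefficients. Then $f(y)\neq0$, and every prime of $k$ that ramifies in $k(P)$ divides all the $f_j(y)$.
\end{lem}

\begin{proof}
The conjugates of $P$ are distinct, so $f(y)\neq0$. Let $\mathfrak P$ be a prime of the Galois closure of $k(P)$ whose inertia group over $k$ contains some $g\neq1$. Define $y_i$ and $s$ as above, using the valuation at $\mathfrak P$. Then $s$ is $\mathfrak P$-integral by Gauss's lemma, and $y_{g(i)}\equiv y_i\pmod{\mathfrak P}$. So $F$ is congruent modulo $\mathfrak P$ to a $\mathfrak P$-integral form in $\Sigma$.
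\end{proof}

Define
$$
\omega=t^{n+1}\frac{\dd t}{t}\wedge\bigwedge_{i,\,j\geq1}\dd x_{ij}\quad\text{(projective case)},\qquad\omega=\bigwedge_{i,\,j\geq1}\dd x_{ij}\quad\text{(integral case)}.
$$
This is $G$-invariant up to sign, so it is a volume form on $\kb(Y)$. For $v$ as in \S\ref{ss:val}, put
$$
A_0(v)=A(\omega,v)-a\,v(F),\qquad\kappa(v)=v(f)-b\,v(F).
$$
Then $\kappa(v)\geq0$, with strict inequality exactly when the residues of the $y_i$ take at most $e-\ind(G)$ values. The next lemma is where we use the hypothesis $n\ind(G)\geq3$.

\begin{lem}\label{lem:terminal}
We have $A_0(v)\geq\kappa(v)/b$. If $v(F)=0$, then $A_0(v)\geq1+\kappa(v)/b$.
\end{lem}

\begin{proof}
Let $\dd y=\bigwedge_i\bigwedge_{j\neq j(i)}\dd y_{ij}$. The change of chart on $\P^n$ gives
$$\bigwedge_{j\geq1}\dd x_{ij}=\pm y_{i0}^{-n-1}\bigwedge_{j\neq j(i)}\dd y_{ij}.$$
Hence $A_0(v)=A(\omega_0,v)$, where
$$
\omega_0=\frac{\dd s}{s}\wedge\dd y\quad\text{(projective case)},\qquad\omega_0=\frac{\dd y}{\prod_iy_{i0}}\quad\text{(integral case)}.
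$$
Each $y_{i0}$ is either $1$ or one of the coordinates in $\dd y$, so $A_0(v)\geq0$ by (A3).

Suppose that $\delta_{ii'}>0$. Pick $j\neq j(i)$, with $j\neq0$ in the integral case; this is possible as $n\geq2$ there. Replacing the coordinate $y_{i'j}$ by $y_{i'j}-y_{ij}$ does not change $\dd y$, so (A3) gives $A_0(v)\geq\delta_{ii'}$.

Next, restrict $F$ to a line with indeterminate coefficients and take the discriminant of the resulting binary form. The coefficients of this discriminant are homogeneous of degree $2e-2$ in $F$, and they vanish on $\Sigma$. By Gauss's lemma, their least valuation is $(2e-2)v(F)+2\sum_{i<i'}\delta_{ii'}$. Multiplying them by $(b-2e+2)$-th powers of the coefficients of $F$ gives elements of the span of $f$. Therefore
\begin{equation}\label{eq:lct}
\kappa(v)\leq2\sum_{i<i'}\delta_{ii'}\leq e^2A_0(v),
\end{equation}
which proves the first assertion.

Now let $v(F)=0$. In the integral case this means that $\omega_0=\dd y$.
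\vskip1mm\noindent
$\bullet$ Suppose that $\kappa(v)=0$. Then $g=1$ by Lemma \ref{lem:val}(3), so the extension of $v$ is normalized, and $A_0(v)\geq1$ by (A3).
\vskip1mm\noindent
$\bullet$ Suppose that $\kappa(v)>0$ and $g=1$. For at least $\ind(G)$ indices $i'$ there is $i<i'$ with $v(y_{i'}-y_i)\geq1$. Using these differences as coordinates gives $A_0(v)\geq n\ind(G)\geq3$.
\vskip1mm\noindent
$\bullet$ Suppose that $g\neq1$. Take a cycle of $g$ of length $\ell$, and an index $j$ different from the common value of $j(i)$ on it. Replace the $\ell$ coordinates $y_{ij}$ by linear combinations that are eigenvectors of $g$. The eigenvalues are the $\ell$-th roots of unity. By \eqref{eq:inertia}, the valuations of the eigenvectors, which are nonnegative, are congruent to $0,1/\ell,\dots,(\ell-1)/\ell$ modulo $1$. So they add up to at least $(\ell-1)/2$. Summing over all cycles and all $j$ gives $A_0(v)\geq n\ind(g)/2\geq3/2$.
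\vskip1mm
In the last two cases, \eqref{eq:lct} yields $A_0(v)=\frac23A_0(v)+\frac13A_0(v)\geq1+\kappa(v)/(3e^2)$.
\end{proof}

\begin{lem}\label{lem:sieve}
Let $\gamma\in(0,1)$ be rational, and let $Y'=Y\times\Gm$, with coordinate $m$ on $\Gm$. Give the coefficients of $F$ weight $1$, the function $m$ weight $b$, and the functions $f_j/m$ weight $b-\gamma$. Then $Y'$ has exponent at most $a-\gamma/b$.
\end{lem}

\begin{proof}
Take $\omega'=m^{-1/b}\,\omega\wedge\dd m/m$, and let $v$ be a normalized valuation of $\kb(Y')$. Write $A_0$ and $\kappa$ for the values at the restriction of $v$ to $\kb(Y)$. Both are $0$ if this restriction is trivial. Otherwise it is an integer multiple of a normalized valuation, and the conclusions of Lemma \ref{lem:terminal} hold for it. By the definition of $\lambda=\lambda(v)$,
$$
v(F)\geq-\lambda,\qquad -b\lambda\leq v(m)\leq b\,v(F)+\kappa+(b-\gamma)\lambda.
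$$
Hence (A1) and (A4) give
\begin{equation}\label{eq:sieve}
A(\omega',v)\geq a\,v(F)+A_0-\frac{v(m)}b\geq(a-1)v(F)+\Big(A_0-\frac\kappa b\Big)-\Big(1-\frac\gamma b\Big)\lambda.
\end{equation}
The right side is at least $-(a-\gamma/b)\lambda$.

Suppose that $\lambda=0$. If $v$ is trivial on $\kb(Y)$, then $v(m)=0$, and $A(\omega',v)\geq1$ by (A4). Otherwise the right side of \eqref{eq:sieve} is at least $1$. This follows from $a\geq2$ when $v(F)\geq1$, and from Lemma \ref{lem:terminal} when $v(F)=0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:tail}}\label{ss:complete}
Fix a rational $\gamma\in(0,1)$ with $\gamma\leq\eta/(de^2)$. Apply Lemma \ref{lem:count} to $Y'$ with $\varepsilon=\gamma/(2b)$. The resulting closed set lies in the zero set of a nonzero $\Psi\in k[V][t,m]$, of degree less than $D$, say. Choose a proper closed $Z\subset\Sym^e\P^n$ that contains the image of the common zero set of the coefficients of $\Psi$, and all cycles not supported in $\A^n$.

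Let $P$ be a $G$-point with $H(P)\leq X$, $[P]\notin Z$ and $|\Delta_{k(P)}|>X^\eta$. Let $y=(\langle P\rangle,t)$ and $\bT$ be given by Lemma \ref{lem:lift}, and let $\mathfrak r$ be the product of the primes of $k$ that ramify in $k(P)$. Wild ramification contributes a bounded factor to the discriminant, so $|\Delta_{k(P)}|\ll(\Nm\mathfrak r)^e$. Together with Lemma \ref{lem:ram}, this gives
$$
|\bT|^\gamma\ll\Nm\mathfrak r\ll|\bT|^b.
$$
Choose $\gamma'\in[\gamma,b]$ with $\Nm\mathfrak r\asymp|\bT|^{\gamma'}$. Write $\mathfrak r\mathfrak c=(m)$, where $\mathfrak c$ belongs to a fixed finite set of integral ideals. After multiplying $m$ by a unit, we have $|\sigma m|\asymp T_\sigma^{\gamma'}$ for all $\sigma$. By Lemma \ref{lem:ram} the numbers $f_j(y)/m$ have bounded denominators, and
$$
|\sigma m|\ll T_\sigma^b,\qquad|\sigma(f_j(y)/m)|\ll T_\sigma^{b-\gamma}.
$$

The polynomial $\Psi(\langle P\rangle,\cdot,\cdot)$ is nonzero. We can therefore make $\Psi(y,m)$ nonzero by multiplying $m$, and in the projective case also $t$, by suitable integers in $[1,D]$. The point $(y,m)\in Y'(k)$ is then counted in Lemma \ref{lem:count}, for a fixed value of $N$. Summing over the boxes, the number of such $P$ is $O(B^{a-\gamma/(2b)}(\log2X)^d)$. This proves Theorem \ref{thm:tail}.\qed

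\section{Proof of Theorems \ref{thm:main1}, \ref{thm:main2} and \ref{thm:groups}}\label{sec:main}
Let $G$ and $n$ be as in Theorem \ref{thm:groups}. We write $N(X;Z)$ for $N_k(n,G,X;Z)$ or $N_{\cO_k}(n,G,X;Z)$, according to the case.

\subsection{Summation over the extensions}

\begin{claim}\label{clm:sum}
The series $\sum_{K\in\cC_G}c_K$ converges. There are $\delta>0$ and a proper closed $Z_1\subset\Sym^e\P^n$ such that for every proper closed $Z\supset Z_1$,
$$
N(X;Z)=\sum_{K\in\cC_G}M_K(X)+O(X^{dea-\delta}).
$$
\end{claim}

\begin{proof}
Let $\eta=1/(8(n+e+1))$, and let $Z_1$ and $\delta_1\leq1/4$ be given by Theorem \ref{thm:tail}. By \cite{Sch95b} there are $O(D^e)$ fields $K\in\cC_e$ with $|\Delta_K|\leq D$. So the error terms of Lemma \ref{lem:fixed}, summed over all $K$ with $|\Delta_K|\leq X^{2\eta}$, amount to $O(X^{dea-1/4})$.

We first compare Lemma \ref{lem:fixed} with Theorem \ref{thm:tail} for the fields $K\in\cC_G$ with $X^\eta<|\Delta_K|\leq X^{2\eta}$. Since $M_K(X)\geq c_KX^{dea}$, the sum of $c_K$ over these fields is $O(X^{-\delta_1})$. Applying this to $X,X^2,X^4,\dots$ gives, for $X\geq2$,
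\begin{equation}\label{eq:seriestail}
\sum_{\substack{K\in\cC_G\\|\Delta_K|>X^\eta}}c_K\ll X^{-\delta_1}.
\end{equation}
In particular the series converges.

Now use Lemma \ref{lem:fixed} for the fields with $|\Delta_K|\leq X^\eta$, and Theorem \ref{thm:tail} for all the others. Since $M_K(X)\ll c_KX^{dea}(\log2X)^{de}$, the bound \eqref{eq:seriestail} lets us complete the sum of the main terms. The claim follows with $\delta=\delta_1/2$.
\end{proof}

\subsection{Shrinking the exceptional set}
Put $\nu=\lceil(n+3)/2\rceil$, so that $\nu\leq(n+4)/2$.

\begin{lem}\label{lem:sub}
Let $V\subset(\A^n)^e/G$ be an irreducible closed subvariety of dimension $r\geq1$ in which the points $\langle P\rangle$ attached to $G$-points are dense.
\begin{enumerate}
\item If $r\geq e\nu$, then $Y_V$ has exponent at most $a-n+r/e$.
\item If $G$ is primitive and $G\neq A_e,S_e$, then $Y_V$ has exponent at most $a-n+r/e+6$.
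\end{enumerate}
\end{lem}

\begin{proof}
The variety $V$ has dense rational points, so it is geometrically integral and \S\ref{ss:val} applies. Call $J\subset\{1,\dots,e\}\times\{1,\dots,n\}$ a \emph{basis} if $(x_{ij})_{(i,j)\in J}$ is a transcendence basis of $\kb(\widetilde V)$. Put $J_i=\{j\mid(i,j)\in J\}$ and $\dd x_J=\bigwedge_{(i,j)\in J}\dd x_{ij}$.

We first show that $G$ permutes the bases. Choose a point $x\in\widetilde V$ above some $\langle P\rangle$ that lies on no other component of the preimage of $V$. For each $\pi\in G$ there is $\sigma\in\Gal(\kb/k)$ with $\pi x=\sigma x$. Then $\pi\widetilde V=\sigma\widetilde V$, and Galois conjugate varieties have the same bases.

Let $J$ be a basis, and put $\alpha=a-n+r/e$. Define
$$
\omega_V=\prod_{\pi\in G}(\dd x_{\pi J})^{1/|G|},\qquad
\omega=\begin{cases}t^{\alpha}\,\dfrac{\dd t}t\wedge\omega_V&\text{in the projective case},\\[1mm]\omega_V&\text{in the integral case}.\end{cases}
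$$
This is a volume form on $\kb(Y_V)$. Let $v$ be as in \S\ref{ss:val}. From $x_{ij}=y_{ij}/y_{i0}$ we obtain
\begin{equation}\label{eq:expand}
\vartheta_J:=\prod_iy_{i0}^{|J_i|+1}\,\dd x_J=\bigwedge_{i=1}^e\ \sum_{l\in J_i\cup\{0\}}\pm y_{il}\bigwedge_{j\in(J_i\cup\{0\})\setminus\{l\}}\dd y_{ij}.
\end{equation}
As $G$ is transitive, the mean of $|(\pi J)_i|$ over $\pi\in G$ is $r/e$. Hence
$$A(\omega,v)=\alpha v(F)+A_0(v),$$
where $A_0(v)$ is the mean over $\pi$ of $A(s^{-1}\dd s\wedge\vartheta_{\pi J},v)$ in the projective case, and of $A(s\,\vartheta_{\pi J},v)$ in the integral case. Every term in the expansion of \eqref{eq:expand} contains $y_{i0}$ or $\dd y_{i0}$ for each $i$. So (A1) and (A3) give
\begin{equation}\label{eq:A0}
A_0(v)\geq0,\qquad\text{and}\qquad A_0(v)\geq1/\mu\ \text{ if }v(F)=0.
\end{equation}
If $v(F)>0$, we are in the projective case and $A(\omega,v)\geq\alpha\geq1$. Thus the conditions of Definition \ref{def:exp} can fail only when $v(F)=0$ and $g\neq1$.

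\vskip1mm
(1) Let $I\subset\{1,\dots,e\}$. The mean of $\sum_{i\in I}|(\pi J)_i|$ over $\pi\in G$ is $r|I|/e\geq\nu|I|$. So the $x_{ij}$ with $i\in I$ have transcendence degree at least $\nu|I|$. By Rado's theorem on independent transversals \cite{Rad42}, applied to $\nu$ copies of each set $\{i\}\times\{1,\dots,n\}$, we can choose the basis $J$ with $|J_i|\geq\nu$ for all $i$.

Suppose that $v(F)=0$ and that $g$ has a cycle of length $\ell\geq2$. Choose $\lfloor\ell/2\rfloor$ disjoint pairs $\{i,i'\}$ in this cycle. A nonzero term of $\vartheta_{\pi J}$ contains at least $\nu$ of the $n$ differentials $\dd y_{ij}$ with $j\neq j(i)$, and likewise for $i'$. Since $j(i)=j(i')$, it contains $\dd y_{ij}\wedge\dd y_{i'j}$ for at least $2\nu-n\geq3$ indices $j$. For these we replace $y_{i'j}$ by $y_{i'j}-y_{ij}$. Then (A3) and Lemma \ref{lem:val} give $A_0(v)\geq3\lfloor\ell/2\rfloor/\ell\geq1$, as required.

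\vskip1mm
(2) In the proof of \cite[Theorem 1.3]{BP26}, Ben-Porath constructs for every such $G$ rational numbers $c_{ii'}=c_{i'i}\geq0$, with $c_{ii}=0$, such that
$$
\sum_ic_{i,\pi(i)}\geq2\quad(1\neq\pi\in G),\qquad\sum_{i'}c_{ii'}<6\quad(1\leq i\leq e).
$$
By averaging, we may assume that they are $G$-invariant, with common row sum $R<6$. Choose a linear form $\xi$ for which the functions $\xi(x_i)$ on $\widetilde V$ are distinct, and multiply $\omega$ by
$$
t^R\prod_{i<i'}\big(\xi(x_i)-\xi(x_{i'})\big)^{c_{ii'}}=s^R\prod_{i<i'}\big(\xi(y_i)y_{i'0}-\xi(y_{i'})y_{i0}\big)^{c_{ii'}}.
$$
The result is again a volume form on $\kb(Y_V)$, and $A(\omega,v)$ increases by at least $Rv(F)+\sum_{i<i'}c_{ii'}\delta_{ii'}$. If $i\neq i'$ lie in a cycle of $g$ of length $\ell$, then $g^l(i)=i'$ for exactly $\mu/\ell$ values $0<l<\mu$. Lemma \ref{lem:val}(3) therefore gives
$$
\sum_{i<i'}c_{ii'}\delta_{ii'}\geq\frac1{2\mu}\sum_{l=1}^{\mu-1}\sum_ic_{i,g^l(i)}\geq1-\frac1\mu.
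$$
Together with \eqref{eq:A0}, this shows that $Y_V$ has exponent at most $\alpha+R$.
\end{proof}

\begin{claim}\label{clm:shrink}
Let $C$ be a proper closed subset of $(\P^n)^e/G$. There is a closed $C_0\subset C$ of dimension less than $e\nu$ such that $O(B^{a-1/(2e)})$ of the $G$-points with $H(P)\leq X$ have $\langle P\rangle\in C\setminus C_0$. If $G$ is primitive, $G\neq A_e,S_e$ and $n\geq15$, one can take $C_0=\emptyset$.
\end{claim}

\begin{proof}
We use Noetherian induction on $C$. We may assume that $C$ is irreducible of dimension $r\geq1$ and that the points $\langle P\rangle$ are dense in it. After permuting the homogeneous coordinates in the projective case, $V=C\cap((\A^n)^e/G)$ is nonempty.

If $r\geq e\nu$, then $Y_V$ has exponent at most $a-1/e$, by Lemma \ref{lem:sub}(1) and $r\leq en-1$. If $r<e\nu$, we take $C_0=C$ for the first assertion. For the second, $n\geq15$ gives $\nu+6\leq n$, so Lemma \ref{lem:sub}(2) again yields exponent at most $a-1/e$.

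Now apply Lemma \ref{lem:count} to $Y_V$ with $\varepsilon=1/(3e)$, using the boxes of Lemma \ref{lem:lift}. As in \S\ref{ss:complete}, if $\langle P\rangle$ lies outside a proper closed subset of $V$, then its lift avoids the exceptional set, after multiplying $t$ by a bounded integer in the projective case. This gives the required bound outside a proper closed subset of $C$, to which the induction hypothesis applies.
\end{proof}

\subsection{Completion of the proofs}
Apply Claim \ref{clm:shrink} to the preimage $C$ of $Z_1$, and let $Z_0\subset Z_1$ be the image of $C_0$. For every proper closed $Z\supset Z_0$ we have
$$
N(X;Z)=N(X;Z\cup Z_1)+O(X^{dea-d/2}).
$$
Theorem \ref{thm:groups} now follows from Claim \ref{clm:sum}.

If $n\geq3$, then $n\ind(G)\geq3$ for every transitive $G\leq S_e$. Summing over the conjugacy classes of such groups, and taking the union of the sets $Z_0$, gives Theorems \ref{thm:main1} and \ref{thm:main2}.\qed

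\section{Proof of Corollary \ref{cor:forms}}\label{sec:forms}
For a point $P$ of degree $e$, let $F_P$ be the product of the linear forms attached to its conjugates. The map $P\mapsto F_P$ is $e$-to-one onto the classes of irreducible decomposable forms of degree $e$.

Fix $K\in\cC_e$. By Gauss's lemma, the ratio $H(F_P)/H(P)^e$ for $k(P)=K$ is given by a continuous function on $\P^n(K\otimes_\Q\R)$. It is bounded above and below by positive constants depending only on $n$ and $e$ \cite[\S1.6]{BG06}. The points of $\P^n(K)$, ordered by height, equidistribute in $\P^n(K\otimes_\Q\R)$ with respect to a measure with continuous density \cite[\S6]{Pey95}. By Schanuel's theorem and Lemma \ref{lem:fixed}, those with $k(P)\neq K$ or $[P]\in Z$ have density zero. Hence
$$
\#\{P\mid k(P)=K,\ [P]\notin Z,\ H(F_P)\leq X\}\sim S'_KX^{d(n+1)},
$$
where $S'_K\asymp S_K(n)$ does not depend on $Z$.

For fixed $D$, subtract from Theorem \ref{thm:main1} the contributions of the finitely many fields with $|\Delta_K|\leq D$. This shows that the remaining fields account for
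$$
\ll\Big(\sum_{|\Delta_K|>D}S_K(n)+o(1)\Big)X^{d(n+1)}
$$
points with $[P]\notin Z$ and $H(F_P)\leq X$, with an implied constant independent of $D$. Letting $X\to\infty$ and then $D\to\infty$ proves the corollary, with $c=e^{-1}\sum_{K\in\cC_e}S'_K$.\qed

\end{document}
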